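\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\lbr}{\lambda_{\mathrm{br}}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\title[Calibrations from stability]{Calibrations and holomorphicity from stability on branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a closed oriented embedded minimal surface in an arbitrary Riemannian manifold is uniformly stable on its finite branched covers if and only if it is strictly calibrated in a neighborhood. No assumption is made on the curvature, the genus or the codimension, and unbranched covers do not suffice. We also obtain holomorphicity in every dimension: a closed cooriented minimal submanifold of codimension two in a flat torus is stable on its branched covers if and only if it is locally the product of a complex hypersurface and a flat factor. In an even-dimensional manifold with positive isotropic curvature, no closed cooriented minimal submanifold of codimension two is stable on all its branched covers.
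\end{abstract}
\maketitle

\section{Introduction}

A submanifold $\Sigma$ is calibrated if it carries the volume form induced by a closed ambient form of comass one \cite{HL}. Complex submanifolds of K\"ahler manifolds are the basic examples. Calibrated submanifolds are stable, and a long-standing problem is to find the stability condition that implies the converse. Ordinary stability is enough in $\mathbb{CP}^n$ by Lawson--Simons \cite{LS73}, and for closed oriented surfaces in flat four-tori by Micallef \cite{Mic84,Mic86}. It is not enough for surfaces in flat spaces of higher dimension \cite{AM,AMP}.

Schoen \cite{Sch} suggested requiring stability on every finite covering space. After the genus one theorem of Fraser--Schoen \cite{FS}, Li--Wang \cite{LW} proved that closed covering stable surfaces in flat tori are holomorphic, and that there are none in manifolds with positive isotropic curvature. Other recent holomorphicity theorems for surfaces in flat space are in \cite{CKM,EFM,ST}. These results on surfaces depend on a sign of the ambient curvature and on the complex structure of the surface.

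In this paper we remove each of these two restrictions by letting the covers branch. We say that $\Sigma$ is \emph{stable on branched covers} if $\Sigma\setminus Z$ is covering stable for every closed submanifold $Z$ of codimension two. We write $\lbr(\Sigma)$ for the bottom of the spectrum of the Jacobi operator over all such covers (Definition \ref{def:br}).

Our first main result identifies this condition in an arbitrary ambient manifold. Let $\Sigma$ be an oriented embedded surface, and let $T\Sigma$ also denote the set of its oriented tangent planes in the Grassmann bundle of $M$. We call $\Sigma$ \emph{strictly calibrated} if there are $c>0$ and a smooth closed two-form $\varphi$ on a neighborhood $U$ of $\Sigma$ such that
\begin{equation}\label{eq:strict}
\varphi|_{T\Sigma}=1,\qquad \varphi(\xi)\le 1-c\,\dist(\xi,T\Sigma)^2
\end{equation}
for every oriented two-plane $\xi$ over $U$.

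\begin{theorem}\label{thm:cal}
Let $\Sigma$ be a closed connected oriented minimal surface embedded in a Riemannian manifold $(M,g)$ of dimension at least $3$.
\begin{enumerate}[\rm (i)]
\item $\lbr(\Sigma)>0$ if and only if $\Sigma$ is strictly calibrated.
\item $\Sigma$ is stable on branched covers if and only if, for every $\varepsilon>0$, it is strictly calibrated for the metric $(1+\varepsilon d_\Sigma^2)g$. Here $d_\Sigma$ is the distance to $\Sigma$.
\end{enumerate}
\end{theorem}

Branching cannot be omitted. In Section \ref{sec:ex} we construct a strictly stable minimal sphere, necessarily covering stable, with $\lbr<0$.

A strictly stable submanifold minimizes area in a small neighborhood \cite{Wh94}. In higher codimension, however, multiples of a minimizer need not minimize \cite{Mor,Wh84}. Theorem \ref{thm:cal} settles the local question for surfaces, apart from the borderline case $\lbr=0$.

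\begin{corollary}\label{cor:mult}
If $\lbr(\Sigma)>0$, there is a neighborhood $U$ of $\Sigma$ such that, for every $m\geq1$, the cycle $m\Sigma$ is the unique integral cycle of least mass in its homology class in $U$. If $\lbr(\Sigma)<0$, there is an $m$ such that $m\Sigma$ is not homologically minimizing in any neighborhood of $\Sigma$.
\end{corollary}

The closest earlier result is Federer's duality theorem \cite{Fed}, by which a cycle that minimizes among all real cycles is calibrated by a bounded measurable form. Theorem \ref{thm:cal} starts from the second variation alone and produces a smooth form. Zhang \cite{Zh} constructs calibrations by making large changes of the metric, whereas in (i) the metric is fixed.

\subsection{Submanifolds of higher dimension}
Our second main result extends the holomorphicity theorems of Micallef and Li--Wang to submanifolds of any dimension and codimension two.

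\begin{theorem}\label{thm:flat}
Let $f:\Sigma^k\to\RR^{k+2}/\Lambda$, $k\ge2$, be a minimal immersion of a closed connected manifold with oriented normal bundle. Then $f$ is stable on branched covers if and only if there are an orthogonal splitting $\RR^{k+2}=E\oplus E_0$ and a constant orthogonal complex structure on $E$ such that every normal space of $f$ is a complex line in $E$.
\end{theorem}

In other words, $\Sigma$ is locally the product of a complex hypersurface of $E$ with $E_0$. We know of no earlier theorem that derives holomorphicity in a flat torus from a stability condition when $k\ge3$. The same argument gives an obstruction in positive curvature.

\begin{theorem}\label{thm:pic}
Let $(M^{k+2},g)$, $k\ge 2$, have positive isotropic curvature. If $k$ is odd, assume also that $K(e,\nu_1)+K(e,\nu_2)\ge0$ for every orthonormal triple $e,\nu_1,\nu_2$. Then every closed minimal immersion $\Sigma^k\to M$ with oriented normal bundle is unstable on some cyclic branched cover.
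\end{theorem}

The hypotheses hold in all dimensions under the condition PIC1, and in particular under strict pointwise $1/4$-pinching.

Our stability hypothesis is stronger than Schoen's. The theorems of \cite{LW} on surfaces need only unbranched covers, and are not superseded. We do not decide whether Theorem \ref{thm:flat} holds for $k\ge3$ under ordinary stability. Theorem \ref{thm:pic} does not settle the Lawson--Simons conjecture on stable submanifolds of $1/4$-pinched manifolds (see \cite{FT}).

\subsection{Proof ideas}
Li--Wang \cite{LW} showed that covering stability persists when the normal bundle is twisted by a flat unitary bundle. Our main step is to allow a twisting bundle with arbitrary curvature. We concentrate the curvature at many points, which become branch points. Near a point with small holonomy angle $2\pi\alpha$, a test section can be damped by $|z|^{|\alpha|}$, as in the zero modes of Aharonov--Casher \cite{AC}. This costs energy $2\pi|\alpha|$. We obtain a twisted stability inequality with an extra term that is linear in the curvature (Proposition \ref{prop:twist}).

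To second order, a calibration is a null Lagrangian whose sum with the integrand of the index form is pointwise positive. If there is none, the Hahn--Banach theorem gives a field of second moments on one-jets of normal sections. We show that such a field determines a twisting bundle and a section. The part of the field that the section does not account for pays for the extra curvature term. This contradicts the twisted inequality.

In codimension two the normal bundle $N$ is a complex line bundle. An $m$-th root of a section of $N^{\otimes m}$ is a normal field on a cyclic branched cover. We take a Gaussian random combination of peak sections, of the kind used by Donaldson \cite{Don} and Shiffman--Zelditch \cite{SZ}, and let $m\to\infty$. The resulting integral inequality is the reverse of a pointwise consequence of the Ricci equation. Its equality case gives the complex structure.

\section{Preliminaries}

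\subsection{The index form}
Let $\Sigma^k\to M$ be a closed minimal immersion with normal bundle $N$, normal connection $\nabla$ and shape operators $A_s$. The index form is
\begin{equation}\label{eq:Q}
Q(s)=\int_\Sigma\big(|\nabla s|^2-\langle Ps,s\rangle\big)\,d\mu,\qquad
\langle Ps,s\rangle=|A_s|^2+\sum_{i=1}^kR(e_i,s,e_i,s).
\end{equation}
The first formula makes sense for any Euclidean bundle $N$ with a metric connection and a symmetric endomorphism $P$, and we will use it in this generality. We extend $Q$ to $N_\CC=N\otimes\CC$ as a Hermitian form.

\begin{definition}\label{def:br}
A \emph{branched cover} of $\Sigma$ is a finite unbranched cover $X\to\Sigma\setminus Z$, where $Z$ is a closed submanifold of codimension two, possibly empty. We set
\[
\lbr=\inf\ Q(s)\Big/\int_X|s|^2\,d\mu ,
\]
where the infimum is over all branched covers $X$ and all nonzero compactly supported sections $s$ of the pullback of $N$ to $X$. We say $\Sigma$ is \emph{stable on branched covers} if $\lbr\ge0$.
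\end{definition}

Let $E$ be a Hermitian bundle with a unitary connection, and let $D$ be the induced connection on $\Hom(E,N_\CC)$. The twisted index form is
\[
Q_E(S)=\int\big(|DS|^2-\tr(S^*PS)\big)\,d\mu .
\]
If $\Sigma$ is an oriented surface, we write the curvature of $E$ as $-iK_E\,d\mu$, with $K_E$ Hermitian. For a Hermitian or skew-symmetric matrix $H$ we put $|H|=(H^*H)^{1/2}$. When we mean the Hilbert--Schmidt norm of such a matrix, we say so; for $S$, $DS$ and the shape operators, $|\cdot|$ is always that norm.

\subsection{Null Lagrangians}
Let $\Sigma$ be an oriented surface. Given a skew endomorphism $\omega$ of $N$ and a one-form $B$ with values in symmetric endomorphisms, define the one-form
\[
\theta(s)=\langle\omega s,\nabla s\rangle+\langle Bs,s\rangle .
\]
Second derivatives of $s$ enter $d\theta(s)$ only through the curvature of $N$. Hence $d\theta$ is a quadratic form in the one-jet $(s,\nabla s)$, with values in two-forms. We call these forms \emph{null Lagrangians}. Changing the metric connection only changes $B$, so the class of null Lagrangians does not depend on it.

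\subsection{Positive isotropic curvature}
A manifold has positive isotropic curvature \cite{MM} if
\begin{equation}\label{eq:pic}
R_{1313}+R_{1414}+R_{2323}+R_{2424}>2|R_{1234}|
\end{equation}
for every orthonormal four-frame.

\section{Branched Covers and the Twisted Index Form}

In this section $\Sigma$ is a closed oriented surface and $(N,\nabla,P)$ satisfies $\lbr\ge0$. Our goal is the following inequality.

\begin{proposition}\label{prop:twist}
Let $E\to\Sigma$ be a Hermitian bundle with a unitary connection. Suppose $K_E=K_+-K_-$, where $K_\pm$ are smooth nonnegative Hermitian endomorphisms. Then every smooth section $S$ of $\Hom(E,N_\CC)$ satisfies
\[
Q_E(S)+\int_\Sigma\tr\big(S(K_++K_-)S^*\big)\,d\mu\ge0 .
\]
\end{proposition}

We begin with flat bundles, following \cite[Section 3]{LW}. We use the theorem of Lubotzky--Shalom \cite{LuSh} that a finitely generated free group $\Gamma$ has property FD, in the following form. Let $\rho$ be an irreducible finite-dimensional unitary representation and $v$ a vector. On any finite subset of $\Gamma$, the function $\langle\rho(\cdot)v,v\rangle$ is a limit of functions $\langle\rho'(\cdot)w,w\rangle$, where $\rho'$ is a finite-dimensional unitary representation with finite image.

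\begin{lemma}\label{lem:flat}
Let $Z\subset\Sigma$ be finite and nonempty, and let $E$ be a flat unitary bundle over $\Sigma\setminus Z$. Let $S$ be a bounded, locally Lipschitz section of $\Hom(E,N_\CC)$ with $\int|DS|^2<\infty$. Then $Q_E(S)\ge0$.
\end{lemma}

\begin{proof}
Using logarithmic cutoffs at $Z$ and smoothing, we may assume that $S$ is smooth and compactly supported. We may also assume that the holonomy representation $\rho$ of $E^*$ is irreducible. The group $\Gamma=\pi_1(\Sigma\setminus Z)$ is free. Fix $v\neq0$ and $\gamma_1,\dots,\gamma_r\in\Gamma$ such that the vectors $\rho(\gamma_\alpha)v$ form a basis.

On the universal cover choose a compactly supported function $\chi$ whose translates sum to $1$ over the support of $S$. Write $\chi\widetilde S=\sum_\alpha s_\alpha\otimes\rho(\gamma_\alpha)v$, where $\widetilde S$ is the lift of $S$. For any unitary representation $\rho'$ and any vector $w$, the sum
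\[
S'=\sum_{\gamma\in\Gamma}\sum_\alpha(\gamma\cdot s_\alpha)\otimes\rho'(\gamma\gamma_\alpha)w
\]
descends to a compactly supported section twisted by $\rho'$. It equals $S$ when $(\rho',w)=(\rho,v)$. Its index form is a finite linear combination of the numbers $\langle\rho'(\gamma)w,w\rangle$, with coefficients independent of $(\rho',w)$.

If $\rho'$ has finite image, then on a finite cover $S'$ becomes a tuple of sections of $N_\CC$, so its index form is nonnegative. Property FD gives the assertion.
\end{proof}

\begin{lemma}\label{lem:vortex}
For every smooth unitary connection on $E\to\Sigma$ and every smooth $S$,
\[
Q_E(S)+\int_\Sigma\tr\big(S|K_E|S^*\big)\,d\mu\ge0 .
\]
\end{lemma}

\begin{proof}
Subdivide a fixed smooth triangulation into triangles $T$ that are uniformly bi-Lipschitz to an equilateral triangle of side $\eta$. All constants below are independent of $T$ and $\eta$.

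In each $T$ choose a point $p$ and an isothermal coordinate $z$ centered at $p$. Choose them so that the disk $\Delta=\{|z|<r_0\}$, where $r_0$ is comparable to $\eta$, lies in $T$ at distance comparable to $\eta$ from $\partial T$. Choose a locally Lipschitz map $\tau:T\setminus\{p\}\to\RR/2\pi\mathbb Z$ with the following properties: it equals $\arg z$ on $\Delta$, it parametrizes $\partial T$ with constant speed, and $|d\tau|\le C/\eta$ outside $\Delta$.

In the radial gauge centered at $p$, the connection form of $E$ is $O(\eta)$. The holonomy around $\partial T$ is $e^{2\pi iH}$, where $H$ is Hermitian and
\begin{equation}\label{eq:H}
2\pi H=\mu(T)\,K_E(p)+O(\eta^3).
\end{equation}
Let $\Pi(\tau)=I+O(\eta^2)$ be the parallel transport along $\partial T$. The matrix $\Pi(\tau)e^{-iH\tau}$ is single-valued on $\partial T$. It extends to a unitary change of frame on $T$ whose derivative is $O(\eta)$. In the new frame the connection form is still $O(\eta)$, and its restriction to $\partial T$ is exactly $-iH\,d\tau$.

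On $T\setminus\{p\}$, replace the connection by the flat connection $d-iH\,d\tau$. Parallel transport along the edges is unchanged. These connections therefore fit together to give a flat unitary bundle $E'$ over the complement of the points $p$. Define
\[
S'=S\Phi,\qquad\Phi=\min\{1,r/r_0\}^{|H|},\qquad r=|z| .
\]
This section is bounded, and it is locally Lipschitz because $\Phi=I$ near the edges.

On $T\setminus\Delta$ we have $D'S'=DS+O(\eta)$. On $\Delta$ we have
\[
D'S'=\big(DS+O(\eta)\big)\Phi+S\Phi\Big(|H|\frac{dr}{r}+iH\,d\tau\Big).
\]
The operator norm of $\Phi$ is at most $1$, so the first term contributes at most $\int_\Delta|DS|^2+O(\eta^3)$ to the energy. Since $H=O(\eta^2)$, the cross term is bounded by $C\eta^2\int_\Delta r^{-1}=O(\eta^3)$.

To treat the second term, diagonalize $H$. For an eigenvalue $\alpha\neq0$ we have
\[
\int_\Delta\frac{2\alpha^2}{r^2}\Big(\frac r{r_0}\Big)^{2|\alpha|}dx\,dy=2\pi|\alpha| .
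\]
By conformal invariance, the second term has energy $2\pi\tr(S|H|S^*)(p)+O(\eta^3)$. Finally, the integral over $T$ of the norm of $\Phi-I$ is $O(\eta^4)$, so the potential term changes by $O(\eta^4)$.

We now use \eqref{eq:H} and the continuity of $H\mapsto|H|$, and sum over the $O(\eta^{-2})$ triangles. This gives
\[
Q_{E'}(S')\le Q_E(S)+\int_\Sigma\tr\big(S|K_E|S^*\big)\,d\mu+o(1)\qquad\text{as }\eta\to0 .
\]
The left side is nonnegative by Lemma \ref{lem:flat}.
\end{proof}

The endomorphisms $K_\pm$ need not commute, and $|K_E|\le K_++K_-$ can fail. So one more step is needed.

\begin{proof}[Proof of Proposition \ref{prop:twist}]
Choose smooth functions $\sigma_j:\Sigma\to[-1,1]$ of mean zero such that $\sigma_j\to0$ weakly and $|\sigma_j|=1$ outside a set of measure $1/j$. Let $\beta_j$ be the coexact one-form with $d\beta_j=\sigma_j\,d\mu$. The $\beta_j$ are bounded in $W^{1,4}$ and converge weakly to $0$. Hence $\beta_j\to0$ uniformly.

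Add $-i(K_++K_-)\beta_j$ to the connection of $E$, and call the result $E_j$. Then $Q_{E_j}(S)\to Q_E(S)$, and
\[
K_{E_j}=(1+\sigma_j)K_+-(1-\sigma_j)K_-+o(1)
\]
uniformly. Where $|\sigma_j|=1$, one of the two terms vanishes, so
\[
|K_{E_j}|=(1+\sigma_j)K_++(1-\sigma_j)K_-+o(1).
\]
Elsewhere $K_{E_j}$ is bounded. Thus $|K_{E_j}|$ converges weakly to $K_++K_-$. Apply Lemma \ref{lem:vortex} to $E_j$ and let $j\to\infty$.
\end{proof}

\section{Construction of the Calibration}

Let $\Sigma$ be a closed oriented surface, and let $q=(|\nabla s|^2-\langle Ps,s\rangle)\,d\mu$ be the integrand of $Q$. We regard $q$ as a quadratic form on one-jets.

\begin{proposition}\label{prop:cert}
If $\lbr>0$, there is a smooth null Lagrangian $d\theta$ such that $q+d\theta$ is positive definite at every point of $\Sigma$.
\end{proposition}

\begin{proof}
Choose a Euclidean bundle $N'$ such that $N\oplus N'$ is trivial. Give it any metric connection, and set $P=-I$ on it. The direct sum still has $\lbr>0$. A null Lagrangian for the sum restricts to one for the parallel subbundle $N$. We may therefore assume that $N=\Sigma\times\RR^\ell$ and $\nabla=d+\Gamma$. We write its sections as maps $u:\Sigma\to\RR^\ell$.

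\emph{Step 1: separation.} Suppose the conclusion fails. Consider the Banach space of continuous quadratic forms in $(u,du)$ with values in two-forms. The affine subspace $\{q+d\theta\}$ misses the open cone of positive definite forms. By the Hahn--Banach theorem there is a nonzero functional $\cM$ such that
\begin{enumerate}[\rm (a)]
\item $\cM\geq0$ on nonnegative forms,
\item $\cM=0$ on null Lagrangians,
\end{enumerate}
and $\cM(q)\le0$. We will show that (a) and (b) imply
\begin{equation}\label{eq:goal}
\cM(q)\ge\lbr\,\cM(|u|^2d\mu).
\end{equation}
This forces $\cM(q)=\cM(|u|^2d\mu)=0$. But $q+C|u|^2d\mu$ is positive definite for large $C$, so $\cM=0$, a contradiction.

\emph{Step 2: smoothing.} An orientation-preserving diffeomorphism $\psi$ acts on quadratic forms by $(\psi\cdot L)(u)=\psi^*\big(L(u\circ\psi^{-1})\big)$. This action preserves nonnegative forms and null Lagrangians.

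Let $X_1,\dots,X_d$ be vector fields spanning $T\Sigma$, and let $\psi_t$ be the time-one flow of $\sum t_iX_i$. For a mollifier $\rho_\eta$ on $\RR^d$, put
\[
\cM_\eta(L)=\int\cM(\psi_t\cdot L)\,\rho_\eta(t)\,dt+\eta\sum_{a=1}^\ell\int_\Sigma L(e_a),
\]
where the $e_a$ are the constant maps given by the standard basis. Then $\cM_\eta$ satisfies (a) and (b), and $\cM_\eta(L)\to\cM(L)$ as $\eta\to0$. Since $t\mapsto\psi_t(x)$ is a submersion near $t=0$, the functional $\cM_\eta$ has a smooth density. It suffices to prove \eqref{eq:goal} for $\cM_\eta$.

The density consists of a matrix-valued function $C$, one-form $A$ and two-tensor $G$. One computes $\cM_\eta(L)$ by substituting
\[
uu^T\mapsto C,\qquad \partial_iu\,u^T\mapsto A_i,\qquad \partial_iu\,\partial_ju^T\mapsto G_{ij}
\]
in $L$ and integrating. By (a), the block matrix formed by $C$, $A_i$ and $G_{ij}$ is nonnegative. The last term in $\cM_\eta$ makes $C$ positive definite. Hence the Schur complement
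\[
Y_{ij}=G_{ij}-A_iC^{-1}A_j^T
\]
is a nonnegative block matrix. Applying (b) with arbitrary $B$ and $\omega$, and integrating by parts, we obtain
\begin{equation}\label{eq:constraints}
dC=A+A^T,\qquad dA=(G_{21}-G_{12})\,dx^1\wedge dx^2 .
\end{equation}

\emph{Step 3: the twisting bundle.} Put
\[
S=C^{1/2},\qquad a=S^{-1}dS-S^{-1}A\,(S^T)^{-1}.
\]
The first equation in \eqref{eq:constraints} gives $a+a^T=0$. So $d+a$ is a unitary connection on $E=\Sigma\times\CC^\ell$. We regard $S$ as a section of $\Hom(E,N_\CC)$ and write $S_i=\partial_iS-Sa_i$. Then
\[
SS^T=C,\qquad S_iS^T=A_i,\qquad S_iS_j^T=A_iC^{-1}A_j^T,\qquad D_iS=S_i+\Gamma_iS .
\]
Differentiating the second identity gives
\[
dA=-S(da+a\wedge a)S^T+(S_2S_1^T-S_1S_2^T)\,dx^1\wedge dx^2 .
\]
Compare this with \eqref{eq:constraints}. In an oriented orthonormal frame we find
\[
SK_ES^T=i(Y_{12}-Y_{21})=Y_+-Y_-,\qquad
Y_\pm=\tfrac12\big(Y_{11}+Y_{22}\pm i(Y_{12}-Y_{21})\big).
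\]
The matrices $Y_\pm$ do not depend on the frame. They are nonnegative, being half the compressions of $(Y_{ij})$ along the vectors $(1,\mp i)$. Thus $K_E=K_+-K_-$, where $K_\pm=S^{-1}Y_\pm(S^T)^{-1}\ge0$.

The density $(C,A,G)$ differs from the second moments of the columns of $(S,S_i)$ only by $Y$. The tensor $Y$ pairs only with the principal part $|du|^2$ of $q$. Therefore
\begin{align*}
\cM_\eta(q)&=Q_E(S)+\int_\Sigma\tr(Y_{11}+Y_{22})\,d\mu\\
&=Q_E(S)+\int_\Sigma\tr\big(S(K_++K_-)S^*\big)\,d\mu .
\end{align*}
By Proposition \ref{prop:twist}, applied with $P+\lbr I$ in place of $P$, this is at least $\lbr\int|S|^2d\mu=\lbr\,\cM_\eta(|u|^2d\mu)$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cal}]
Suppose $\lbr>0$, and take $\omega$, $B$ and $\theta$ from Proposition \ref{prop:cert}. Use the normal exponential map to identify a neighborhood of $\Sigma$ with a disk bundle in $\pi:N\to\Sigma$. Let $y$ be the tautological section of $\pi^*N$, and define
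\[
\Theta=\langle\omega y,\nabla y\rangle+\langle By,y\rangle,\qquad
\varphi=\pi^*d\mu-\tfrac12\,d\Theta .
\]
The form $\varphi$ is smooth and closed, and $s^*\Theta=\theta(s)$ for every local section $s$.

Every oriented plane close to $T\Sigma$ is tangent to a graph with a small one-jet $(s,p)$, where $p=\nabla s$. Since $\Sigma$ is minimal, the area element of this graph is $d\mu+\frac12q(s,p)+O(|s|^3+|p|^3)$. The pullback of $\varphi$ is $d\mu-\frac12d\theta(s,p)$. Their difference is
\[
\tfrac12(q+d\theta)(s,p)+O(|s|^3+|p|^3)\ge c\,(|s|^2+|p|^2)\,d\mu .
\]
This proves \eqref{eq:strict} for planes near $T\Sigma$.

At $s=0$, the positivity of $q+d\theta$ says that $|p_1|^2+|p_2|^2+2\langle\omega p_1,p_2\rangle>0$ for $p\neq0$. So $\omega$ has operator norm less than $1$. At a point $x\in\Sigma$, the form $\varphi$ is the direct sum of $d\mu$ on $T_x\Sigma$ and $-\langle\omega\,\cdot,\cdot\rangle$ on $N_x$. Hence $\varphi(\xi)<1$ for every oriented plane $\xi\neq T_x\Sigma$ at $x$. By compactness, \eqref{eq:strict} holds for all planes after shrinking $U$ and $c$.

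Conversely, suppose \eqref{eq:strict} holds. Let $s$ be a compactly supported normal field on a branched cover, and put $f_t=\exp(ts)$. Over a compact domain containing the support of $s$, the integral of $f_t^*\varphi$ is independent of $t$ by Stokes' theorem. The tangent plane of $f_t$ has distance at least $|ts|$ from $T\Sigma$. Hence
\[
\operatorname{Area}(f_t)-\operatorname{Area}(f_0)\ge c\,t^2\int|s|^2d\mu+o(t^2),
\]
and $\lbr\ge2c$. This proves (i).

The surface $\Sigma$ remains minimal for $(1+\varepsilon d_\Sigma^2)g$, and its index form becomes $Q(s)+2\varepsilon\int|s|^2$. So $\lbr$ increases by $2\varepsilon$, and (ii) follows from (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
Suppose $\lbr>0$, and let $T$ be an integral cycle homologous to $m\Sigma$ in $U$. By \eqref{eq:strict},
\[
\mathbf M(T)\ge T(\varphi)=m\operatorname{Area}(\Sigma).
\]
Equality forces $T$ to be supported in $\Sigma$, and then $T=m\Sigma$ by the constancy theorem.

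Suppose $\lbr<0$. Choose $s$ with $Q(s)<0$ on a branched cover of some degree $m$. For small $t\neq 0$, the map $\exp(ts)$ defines an integral cycle that is arbitrarily close to $\Sigma$, is homologous to $m\Sigma$, and has smaller mass.
\end{proof}

\section{Stable Minimal Submanifolds of Codimension Two}

In this section $\Sigma^k$ is closed and $N$ is oriented of rank two. We regard $N$ as a Hermitian line bundle with curvature $-iF$, where $F$ is a real two-form. Viewing $F$ as a skew endomorphism of $T\Sigma$, we put $\|F\|=\frac12\tr|F|$.

\begin{lemma}\label{lem:peak}
Let $\varepsilon>0$. For all large $m$, there are finitely many smooth sections $\sigma_a$ of $N^{\otimes m}$ such that, at every point,
\[
\sum_a|\sigma_a|^2=1,\qquad\sum_a|\nabla\sigma_a|^2\le m\,(\|F\|+\varepsilon).
\]
\end{lemma}

\begin{proof}
Put $G=(F^TF+\varepsilon^2k^{-2}I)^{1/2}$. This is smooth and positive definite, and $\frac12\tr G\le\|F\|+\varepsilon/2$.

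For $y\in\Sigma$, let $e_y$ be a unit section of $N$ near $y$ obtained by radial parallel transport. In normal coordinates $v$ centered at $y$, its connection form is $-\frac i2F_y(v,\cdot)+O(|v|^2)$. Fix a cutoff $\chi$ that equals $1$ near $0$ and is supported below the injectivity radius. Define
\[
\sigma_y=\chi(|v|)\,e^{-m\langle G_yv,v\rangle/4}\,e_y^{\otimes m}.
\]
Where $\chi=1$ we have
\[
|\nabla\sigma_y|^2=\tfrac14m^2\big(|G_yv|^2+|F_yv|^2+O(|v|^3)\big)\,|\sigma_y|^2 .
\]
The rest of the support makes an exponentially small contribution.

Fix $x$ and integrate over $y$. Up to relative errors $O(m^{-1/2})$, the weight $|\sigma_y(x)|^2$ is a Gaussian with covariance $(mG_x)^{-1}$. Thus, uniformly in $x$,
\begin{align*}
\frac{\int|\nabla\sigma_y(x)|^2\,d\mu(y)}{\int|\sigma_y(x)|^2\,d\mu(y)}
&=\frac m4\tr\big(G+F^TFG^{-1}\big)(x)+O(m^{1/2})\\
&\le m\Big(\|F\|(x)+\frac\varepsilon2\Big)+O(m^{1/2}).
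\end{align*}
For a fixed large $m$, approximate both integrals uniformly in $x$ by a Riemann sum. This gives finitely many sections with $\sum|\sigma_a|^2>0$ and
\[
\sum|\nabla\sigma_a|^2\le m(\|F\|+\varepsilon)\sum|\sigma_a|^2 .
\]
Dividing every $\sigma_a$ by $(\sum|\sigma_b|^2)^{1/2}$ does not increase the ratio of the two sums.
\end{proof}

\begin{proposition}\label{prop:codim2}
If $Q\ge0$ on every cyclic branched cover of $\Sigma$, then
\[
\int_\Sigma\Big(\|F\|-\frac12\tr P\Big)\,d\mu\ge0 .
\]
\end{proposition}

\begin{proof}
Let $m\ge3$, and let $\sigma$ be a section of $N^{\otimes m}$ that is transverse to the zero section. Its zero set $Z$ is a closed submanifold of codimension two. The set
\[
X=\{t\in N_x:\ x\notin Z,\ t^{\otimes m}=\sigma(x)\}
\]
is a cyclic branched cover of degree $m$, and $t$ is a normal field on it. We have $|t|=|\sigma|^{1/m}$ and $|\nabla t|=|t|\,|\nabla\sigma|/(m|\sigma|)$, so $t$ has finite energy.

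Cutting $t$ off where $|\sigma|$ is comparable to $\delta$ changes $Q(t)$ by $O(\delta^{2/m})$. Hence $Q(t)\ge0$. Since $m\ge3$, the trace-free part of $P$ cancels when we sum over the sheets. We conclude that
\begin{equation}\label{eq:root}
\int_\Sigma\Big(m^{-2}|\sigma|^{2/m-2}|\nabla\sigma|^2-\frac12|\sigma|^{2/m}\tr P\Big)\,d\mu\ge0 .
\end{equation}

Now take $\sigma=\sum_a\zeta_a\sigma_a$, where the $\sigma_a$ come from Lemma \ref{lem:peak} and the $\zeta_a$ are independent standard complex Gaussians. The $\sigma_a$ have no common zero, so $\sigma$ is almost surely transverse to the zero section by Sard's theorem.

At a fixed point, $\sigma$ is a standard complex Gaussian. Writing $\Gamma$ for Euler's function, we have
\[
\mathbb E|\sigma|^{2/m}=\Gamma(1+\tfrac1m),\qquad
\mathbb E|\sigma|^{2/m-2}=\Gamma(\tfrac1m)=m\,\Gamma(1+\tfrac1m).
\]
Moreover $\nabla\sigma=b\otimes\sigma+\xi$, where $b$ is a deterministic covector and $\xi$ is a centered Gaussian independent of $\sigma$. These satisfy $|b|^2+\mathbb E|\xi|^2=\sum_a|\nabla\sigma_a|^2$. Therefore
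\begin{align*}
\mathbb E\big[|\sigma|^{2/m-2}|\nabla\sigma|^2\big]
&=\Gamma(1+\tfrac1m)\big(|b|^2+m\,\mathbb E|\xi|^2\big)\\
&\le m^2\,\Gamma(1+\tfrac1m)\,(\|F\|+\varepsilon).
\end{align*}
Taking expectations in \eqref{eq:root} gives $\int(\|F\|+\varepsilon-\frac12\tr P)\,d\mu\ge0$. Now let $\varepsilon\to0$.
\end{proof}

Let $\nu_1,\nu_2$ be a local oriented orthonormal normal frame with shape operators $A_1,A_2$. Put $h=A_1+iA_2$.

\begin{lemma}\label{lem:ricci}
Under the curvature assumptions of Theorem \ref{thm:pic}, we have $\|F\|<\frac12\tr P$. If $M$ is flat, then $\|F\|\le\frac12\tr P$, and equality at a point implies that the image of $h$ is isotropic there.
\end{lemma}

\begin{proof}
Choose an orthonormal basis that puts $F$ in normal form. It consists of pairs $e_a,e_a'$, together with one further vector $e_0$ if $k$ is odd, and $\|F\|=\sum_a|F(e_a,e_a')|$. The Ricci equation gives
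\[
|F(e_a,e_a')|\le|R(e_a,e_a',\nu_1,\nu_2)|+\big|\langle A_2e_a,A_1e_a'\rangle-\langle A_1e_a,A_2e_a'\rangle\big| .
\]
The second term on the right is at most $\frac12\sum_\alpha(|A_\alpha e_a|^2+|A_\alpha e_a'|^2)$. Under \eqref{eq:pic}, the first is less than $\frac12\sum_\alpha(K(e_a,\nu_\alpha)+K(e_a',\nu_\alpha))$. The vector $e_0$ makes a nonnegative contribution to $\tr P$. Summing over $a$ and using \eqref{eq:Q} proves both inequalities.

Suppose $M$ is flat and equality holds. After interchanging $e_a$ and $e_a'$ where necessary, we have
\[
A_2e_a=A_1e_a',\qquad A_1e_a=-A_2e_a',\qquad he_0=0 .
\]
Hence $h(e_a-ie_a')=0$. The matrix $h$ is symmetric, so its image is orthogonal to its kernel for the complex bilinear form. The image therefore lies in the span of the vectors $e_a-ie_a'$, which is isotropic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pic}]
Combine Proposition \ref{prop:codim2} and Lemma \ref{lem:ricci}.
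\end{proof}

For the rest of this section, $f:\Sigma\to\RR^{k+2}/\Lambda$ is a minimal immersion, and we identify all tangent and normal spaces with subspaces of $\RR^{k+2}$. The immersion is real analytic. Let $\cG$ be its Gauss map, and let
\[
\cN=\ker d\cG=\ker A_1\cap\ker A_2
\]
be the relative nullity. Fix a small connected open set $U$ on which $\cN$ has constant dimension and $h$ has constant rank. We use the standard fact that $\cN$ is integrable on $U$, that $f$ maps its leaves onto open pieces of affine subspaces, and that $\cG$ is constant along them \cite[Chapters 1 and 7]{DT}.

\begin{lemma}\label{lem:nullity}
The subspace $\cN_x\subset\RR^{k+2}$ is independent of $x\in U$.
\end{lemma}

\begin{proof}
Let $v$ be a local section of $\cN$, and put $\phi_t(x)=\exp^\Sigma_x(tv(x))$. The identities
\[
f(\phi_t(x))=f(x)+tv(x),\qquad\cG(\phi_t(x))=\cG(x)
\]
hold for small $t$. By analyticity in $t$, they hold for all $t$. Differentiating in a direction $X\in T_x\Sigma$ gives
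\begin{equation}\label{eq:null}
d\cG_{\phi_t(x)}(X+t\,\partial_Xv)=d\cG_x(X).
\end{equation}

We claim that the curve $\gamma(t)=\phi_t(x)$ returns arbitrarily close to $x$ at arbitrarily large times. Since $f$ is an isometric immersion of a closed manifold, there is $r>0$ such that $d_\Sigma(p,p')\le r$ implies $d_\Sigma(p,p')\le2\,d(f(p),f(p'))$. By compactness, there are $t_j',t_j''$ with
\[
t_j=t_j''-t_j'\to\infty,\qquad \delta_j=d_\Sigma(\gamma(t_j'),\gamma(t_j''))\to0 .
\]
The distance in the torus between $f(\gamma(t_j'+s))$ and $f(\gamma(t_j''+s))$ is independent of $s$, and is at most $\delta_j$. Once $2\delta_j<r$, continuity in $s$ gives $d_\Sigma(\gamma(t_j'+s),\gamma(t_j''+s))\le2\delta_j$ for all $s$. Taking $s=-t_j'$ shows that $\gamma(t_j)\to x$.

Divide \eqref{eq:null} by $t=t_j$ and let $j\to\infty$. We obtain $d\cG_x(\partial_Xv)=0$, that is, $\partial_Xv\in\cN_x$. Hence $\cN$ is constant on $U$.
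\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Suppose $f$ is stable on branched covers. By Proposition \ref{prop:codim2} and Lemma \ref{lem:ricci}, the image of $h$ is isotropic at every point.

Let $\nu=\nu_1+i\nu_2$ on $U$, and write $(\cdot,\cdot)$ for the complex bilinear form on $\CC^{k+2}$. We have $\partial_X\nu=-hX$ modulo $\CC\nu$. So in local coordinates
\[
W=\operatorname{span}_\CC\{\nu,\partial_1\nu,\dots,\partial_k\nu\}=\CC\nu\oplus\operatorname{im}h ,
\]
and this is an isotropic subbundle of $U\times\CC^{k+2}$. The orthogonal complement of $W\oplus\overline W$ is $\ker h\cap\ker\bar h=\cN_\CC$. Consequently $W^\perp=W\oplus\cN_\CC$.

Differentiating $(\nu,\partial_j\nu)=0$ gives $(\partial_i\partial_j\nu,\nu)=0$. The expression $(\partial_i\partial_j\nu,\partial_l\nu)$ is symmetric in $i,j$. It is skew in $j,l$, because $(\partial_j\nu,\partial_l\nu)=0$. Hence it vanishes. Thus derivatives of sections of $W$ lie in $W^\perp=W\oplus\cN_\CC$. They are also orthogonal to $\cN_\CC$, which is constant by Lemma \ref{lem:nullity}. So they lie in $W$, and $W$ is a constant subspace of $\CC^{k+2}$.

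By analyticity, $\nu_1+i\nu_2\in W$ on all of $\Sigma$. Let $E$ be the real part of $W\oplus\overline W$, and let $E_0=E^\perp$. Let $J$ be the complex structure on $E$ that acts by $-i$ on $W$. It is orthogonal because $W$ is isotropic, and $J\nu_1=\nu_2$. This is the required structure.

Conversely, suppose the normal spaces are complex lines in $E\cong\CC^{r+1}$, and let $\Omega$ be the K\"ahler form of $E$. Then $\Sigma$ is calibrated by the constant form $\frac1{r!}\Omega^r\wedge\operatorname{vol}_{E_0}$. By Stokes' theorem, no compactly supported deformation of a cover of $\Sigma\setminus Z$ decreases volume. So $\Sigma$ is stable on branched covers.
\end{proof}

\section{A Covering Stable Sphere That Is Not Calibrated}\label{sec:ex}

\begin{theorem}
There is a Riemannian four-manifold containing a totally geodesic two-sphere that is strictly stable, and hence covering stable, but is unstable on a double branched cover. In particular, this sphere is not calibrated in any neighborhood.
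\end{theorem}

\begin{proof}
Let $\pi:N\to S^2$ be the line bundle $\mathcal O(1)$ over the unit sphere, with its connection of constant curvature $\frac12$. Let $\vartheta$ be the polar angle, and fix $0<\varepsilon<\frac1{12}$. Put
\[
V=\tfrac13-\cos^2\vartheta,\qquad P=\tfrac12+\varepsilon V-\varepsilon^2 .
\]
Near the zero section of $N$ use the metric $(1-\frac12P|y|^2)\,\pi^*g_{S^2}+|\nabla y|^2$. The zero section is totally geodesic, and its index form is $\int|\nabla s|^2-P|s|^2$.

The two lowest eigenvalues of $\nabla^*\nabla$ on $N$ are $\frac12$ and $\frac72$. The first eigenspace consists of the holomorphic sections. For such a section $s_0$, the function $|s_0|^2$ is the restriction of an affine function on $\RR^3$, so $\int V|s_0|^2=0$. Write $s=s_0+s_1$ with $s_1$ orthogonal to the first eigenspace. Since $|V|\le1$, we have, in $L^2$ norms,
\[
Q(s)\ge2\|s_1\|^2-2\varepsilon\|s_0\|\,\|s_1\|+\varepsilon^2\|s\|^2\ge\tfrac12\varepsilon^2\|s\|^2 .
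\]
So the sphere is strictly stable.

Let $\sigma$ be the holomorphic section of $N^{\otimes2}$ that vanishes at both poles, normalized by $|\sigma|=\sin\vartheta$. Let $t=\sigma^{1/2}$ on the double cover branched at the poles. Then $|t|^2=\sin\vartheta$ and $|\nabla t|^2=2\big|d|t|\big|^2=\cos^2\vartheta/(2\sin\vartheta)$. Per sheet, we have
\[
\int|t|^2=\pi^2,\qquad\int|\nabla t|^2=\frac{\pi^2}2,\qquad\int V|t|^2=\frac{\pi^2}{12}.
\]
Hence $Q(t)=2\pi^2\varepsilon(\varepsilon-\frac1{12})<0$. The inequality persists when $t$ is cut off near the poles. A calibrated surface is stable on branched covers by Stokes' theorem, so the last assertion follows.
\end{proof}

\end{document}
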